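# The Fatou problem for bounded quasiregular mappings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every bounded quasiregular mapping of the unit ball of $\mathbb R^n$ has nontangential limits almost everywhere with respect to some doubling measure on the sphere. In particular, it has such limits on a set of positive Hausdorff dimension. We also construct, in every dimension, a bounded locally injective quasiregular mapping whose radial limits exist only on a set of surface measure zero. The method develops the Jones–Ward idea of designing a random walk whose hitting measure is doubling and is carried by a prescribed set.

## 1. Introduction

Let $n\ge2$. Write $\mathbb B$ for the open unit ball of $\mathbb R^n$, $\mathbb S=\partial\mathbb B$, $d(x)=1-|x|$, and $\Delta(\xi,r)=\mathbb S\cap B(\xi,r)$.

A continuous map $f\in W^{1,n}_{\rm loc}(\mathbb B,\mathbb R^n)$ is *$K$-quasiregular* if $\|Df\|^n\le K\det Df$ almost everywhere. It has *nontangential limit* $f^*(\xi)$ at $\xi\in\mathbb S$ if $f(x)\to f^*(\xi)$ as $x\to\xi$ in every cone $\{|x-\xi|<a\,d(x)\}$, $a>1$. The Borel set of points where this limit exists is denoted $\operatorname{Fat}(f)$. A probability measure $\mu$ on $\mathbb S$ is *doubling* if $\mu(\Delta(\xi,2r))\le C\mu(\Delta(\xi,r))$ for all $\xi$ and $r$.

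### The problem and previous results

Fatou's theorem says that a bounded holomorphic function in the disc has nontangential limits almost everywhere. A planar quasiregular map is a holomorphic function composed with a quasiconformal map, so the case $n=2$ is understood. For bounded $f$, the set $\operatorname{Fat}(f)$ carries a doubling measure, but it can have zero length (Beurling–Ahlfors [BA]) and arbitrarily small dimension (via Tukia [T]).

For $n\ge3$ there is no such factorization. Two questions go back to the early years of the theory (see [MR], [V], [Ra]).

1. Must a bounded quasiregular map of $\mathbb B$ have a radial limit at **even one** point?
2. Must it have radial limits **almost everywhere**?

The best results known to me are the following. This account is from memory, as I could not search the literature.

* Martio and Rickman [MR] obtained radial limits almost everywhere when the multiplicity in $B(0,r)$ is $O((1-r)^{-s})$ for some $s<n-1$. Koskela, Manfredi and Villamor [KMV] and Äkkinen [Ä] refined this, also under growth assumptions.
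* Rajala [Ra] proved that *locally injective* quasiregular maps, $n\ge3$, have radial limits at infinitely many points.
* Martio and Srebro [MS] constructed bounded examples without radial limits on sets of dimension arbitrarily close to $n-1$. See also Heinonen and Rickman [HR]. These sets have surface measure zero.
* For scalar equations, limits on a set of positive dimension are known in the linear uniformly elliptic case [CFMS]. They are also known for equations such as the $p$-Laplacian that can be linearized in nondivergence form [MW], [FGMS]. The components of a quasiregular map solve degenerate nonlinear equations with merely measurable coefficients, to which these results do not apply.

### New results

The answer to the first question is yes, and the answer to the second is no.

**Theorem A.** *Let $f:\mathbb B\to\mathbb R^n$ be bounded and $K$-quasiregular. There is a doubling probability measure $\mu$ on $\mathbb S$, with doubling constant depending only on $n$ and $K$, such that*
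$$\mu(\operatorname{Fat}(f))=1,\qquad f(0)=\int f^*\,d\mu .$$
*Moreover, $\dim_H(\operatorname{Fat}(f)\cap\Delta)\ge\delta(n,K)>0$ for every spherical cap $\Delta$.*

**Theorem B.** *Let $n\ge2$ and $0<\varepsilon<1$. There are a set $E\subset\mathbb S$ with $\dim_HE\le n-2+\varepsilon$ and bounded, locally injective quasiregular maps $f_1,f_2:\mathbb B\to\mathbb R^n$ such that, for every $\xi\in\mathbb S\setminus E$:*

1. *$f_1$ has no limit along any curve in $\mathbb B$ ending at $\xi$;*
2. *$f_2(x)\to0$ as $x\to\xi$.*

Thus, for surface measure, both Fatou's theorem and the F. and M. Riesz uniqueness theorem fail in every dimension. The proof of Theorem A also covers bounded $\mathcal A$-harmonic functions with measurable coefficients, for all $1<p<\infty$ (Theorem A′).

### The idea and its sources

Jones and Ward [JW] put a doubling measure on a small conical limit set by *choosing* the jump probabilities of a walk on Whitney cells. Nondegeneracy of the jumps gives doubling. The remaining freedom is spent on a drift, and a martingale limit theorem determines where the walk lands.

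For Theorem A, we use this freedom to make the walk drift to $\mathbb S$ while the whole vector $f$ is a martingale. For Theorem B, we use nested Whitney grids as in [JW], together with their observation that a large, freely chosen gain in each generation beats a Whitney loss with exponential tails.

Lemma 4.1 is a variant of the Bass–Burdzy box argument. Passing from limits along random paths to nontangential limits follows the tradition of Brelot, Doob and Ancona. The successive rank-one stretchings in Section 5 are inspired by Nash–Kuiper corrugations.

## 2. Analytic preliminaries

Fix $1<p<\infty$ and $\lambda\ge1$. Consider maps $\mathcal A:\mathbb R^n\times\mathbb R^n\to\mathbb R^n$ that are measurable in the first variable, continuous and strictly monotone in the second, and satisfy
$$\mathcal A(x,v)\cdot v\ge\lambda^{-1}|v|^p,\qquad |\mathcal A(x,v)|\le\lambda|v|^{p-1},\qquad \mathcal A(x,tv)=t|t|^{p-2}\mathcal A(x,v)\quad(t\ne0).$$

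Let $\mathcal H=\mathcal H(p,\lambda)$ consist of the continuous $u\in W^{1,p}_{\rm loc}(\mathbb B)$ that solve $\operatorname{div}\mathcal A(x,\nabla u)=0$ weakly for some such $\mathcal A$. This class is closed under multiplication by constants and addition of constants.

We use the following standard facts [HKM, Chapters 3, 6, 7, 14]. The constants in (F2) and (F3) depend only on $n,p,\lambda$.

**(F1) Reshetnyak's theorem.** If $f$ is $K$-quasiregular, then $a\cdot f\in\mathcal H(n,\lambda)$ for every $a\in\mathbb R^n$, where $\lambda=\lambda(n,K)$.

**(F2) Harnack's inequality.** If $u\in\mathcal H$ is nonnegative on $B(x,2r)\subset\mathbb B$, then $\sup_{B(x,r)}u\le H\inf_{B(x,r)}u$. Consequently there is $\kappa>0$ such that every bounded $u\in\mathcal H$ satisfies
$$|u(y)-u(x)|\le C\|u\|_\infty\big(|y-x|/d(x)\big)^\kappa\qquad\text{for }|y-x|<d(x).\tag{2.1}$$

**(F3) Weak Harnack inequality.** There is $q>0$ such that a continuous nonnegative supersolution $v$ in $B(x,4r)$ satisfies
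$$\Big(\frac1{|B(x,r)|}\int_{B(x,r)}v^q\Big)^{1/q}\le C\inf_{B(x,r)}v .$$

We also need the usual boundary decay estimate.

**Lemma 2.1.** *There are $C_0$ and $\beta\in(0,1]$, depending only on $n,p,\lambda$, with the following property. Let $D=B(0,\rho)$ with $0<\rho<1$, let $\zeta\in\partial D$, and let $R,T>0$. Suppose $u\in\mathcal H$ satisfies $u\le0$ on $\partial D\cap B(\zeta,R)$ and $u\le T$ on $D\cap B(\zeta,R)$. Then*
$$u\le C_0(r/R)^\beta T\quad\text{on }D\cap B(\zeta,r),\qquad 0<r\le R .$$

*Proof.* Put $U=\max(u,0)$ in $D$ and $U=0$ outside $D$. By the pasting lemma [HKM, Chapter 7], $U$ is a continuous subsolution in $B(\zeta,R)$. Let $S(r)=\sup_{B(\zeta,r)}U$.

Since $D$ is convex, $U$ vanishes on at least half of $B(\zeta,r)$. For $4r\le R$, applying (F3) to $S(4r)-U$ gives $S(4r)-S(r)\ge cS(4r)$. Iterate this inequality. ∎

By (F1), Theorem A is a special case of the following.

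**Theorem A′.** *Let $f:\mathbb B\to\mathbb R^N$ be bounded, and suppose $a\cdot f\in\mathcal H(p,\lambda)$ for every $a\in\mathbb R^N$. Then the conclusions of Theorem A hold, with constants depending only on $n,p,\lambda$.*

In Sections 3 and 4 we fix such an $f$. Constants there depend only on $n,p,\lambda$ unless otherwise indicated.

## 3. A random walk that makes $f$ a martingale

Let $\sigma_x$ be normalized Lebesgue measure on $B(x,d(x)/4)$.

**Proposition 3.1.** *There are constants $\alpha,\eta\in(0,1)$ and $L\ge2$, and a Borel Markov kernel $(P_x)_{x\in\mathbb B}$, such that for every $x$:*

* **(a)** *$P_x$ is supported in the compact set*
$$W(x)=\{y\in\mathbb B:\ |y-x|\le Ld(x),\ d(y)\ge d(x)/L\};$$
* **(b)** *$P_x\ge\eta\sigma_x$;*
* **(c)** *$\int f\,dP_x=f(x)$;*
* **(d)** *$\int d(y)^\alpha\,dP_x(y)\le\frac34d(x)^\alpha$.*

*Proof.* Set $\alpha=\beta/2$, and choose $L\ge2$ so large that
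$$L^{-\alpha}+C_0(2/L)^\beta L^\alpha<\tfrac14.\tag{3.1}$$
Fix $x$, and write $s=d(x)$ and $\varphi(y)=(d(y)/s)^\alpha$.

*Step 1: drift.* We claim that some probability measure $\nu_x$ on $W(x)$ satisfies
$$\int f\,d\nu_x=f(x),\qquad\int\varphi\,d\nu_x\le\tfrac14 .\tag{3.2}$$
It suffices to show that $(f(x),\frac14)$ belongs to the closed convex set
$$\operatorname{conv}\{(f(y),\varphi(y)):y\in W(x)\}+\big(\{0\}\times[0,\infty)\big).$$

Suppose it does not. By separation, there is $(a,b)\in\mathbb R^N\times\mathbb R$ with
$$a\cdot f(y)-b(\varphi(y)+t)<a\cdot f(x)-b/4\qquad(y\in W(x),\ t\ge0).$$
Letting $t\to\infty$ shows $b\ge0$, and taking $y=x$ shows $b\ne0$. Normalize so that $b=1$. Then
$$u=a\cdot(f-f(x))+\tfrac14\in\mathcal H,\qquad u(x)=\tfrac14,\qquad u<\varphi\ \text{ on }W(x).$$

Let $D=B(0,1-s/L)$, let $\zeta\in\partial D$ be a point nearest to $x$, and let $R=Ls/2$. Then $x\in D\cap B(\zeta,s)$. The set $\overline D\cap B(\zeta,R)$ lies in $W(x)$, and $d\le Ls$ on it. Hence $u\le L^\alpha$ on this set, while $u\le L^{-\alpha}$ on $\partial D\cap B(\zeta,R)$.

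Lemma 2.1, applied to $u-L^{-\alpha}$ with $r=s$, bounds $u(x)$ by the left side of (3.1). This contradicts $u(x)=\frac14$ and proves the claim.

*Step 2: balancing a uniform jump.* Put
$$z=f(x)+\frac1H\Big(f(x)-\int f\,d\sigma_x\Big).$$
We claim that $z\in\operatorname{conv}f(\overline B(x,s/2))$. Otherwise there is an affine function $\ell$ with $\ell(z)<0$ and $v=\ell\circ f>0$ on $\overline B(x,s/2)$. By (F2), $\int v\,d\sigma_x\le Hv(x)$. Therefore
$$\ell(z)=v(x)+\frac1H\Big(v(x)-\int v\,d\sigma_x\Big)\ge\frac{v(x)}H>0,$$
a contradiction. So some probability measure $\nu'_x$ on $\overline B(x,s/2)$ satisfies $\int f\,d\nu'_x=z$.

*Step 3: the kernel.* Define
$$P_x=\frac34\,\nu_x+\frac14\cdot\frac{\sigma_x+H\nu'_x}{1+H}.$$
Properties (a), (b) and (c) hold, with $\eta=1/(4+4H)$. Since $\varphi\le3/2$ on $\overline B(x,s/2)$, we have $\int\varphi\,dP_x\le\frac3{16}+\frac38<\frac34$. This is (d).

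It remains to make the choices measurably. By Carathéodory's theorem, $\nu_x$ and $\nu_x'$ can each be taken to have at most $N+2$ atoms. The admissible tuples ($x$, atoms, weights) form a relatively closed subset of the product of $\mathbb B$ with a compact set, and its section over each $x$ is nonempty. The Kuratowski–Ryll-Nardzewski theorem gives a Borel selection. ∎

Let $(X_k)$ be the Markov chain with this kernel, and let $\mathbb P_x$ be its law when $X_0=x$. By (a), almost surely
$$|X_{k+1}-X_k|\le Ld(X_k)\le L^2d(X_{k+1}).\tag{3.3}$$

**Lemma 3.2.** *Almost surely, $X_k$ converges to a point $X_\infty\in\mathbb S$. There is $M\ge1$ such that, for all $x$,*
$$\mathbb P_x\Big(\sup_k|X_k-x|<Md(x)\Big)\ge\tfrac12 .$$

*Proof.* By (d), $\mathbb E_x\,d(X_k)^\alpha\le(3/4)^kd(x)^\alpha$. Since $\alpha\le1$, (3.3) gives
$$\mathbb E_x\Big(\sum_k|X_{k+1}-X_k|\Big)^\alpha\le\sum_kL^\alpha\,\mathbb E_x\,d(X_k)^\alpha\le4L^\alpha d(x)^\alpha .$$
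Thus the path almost surely has finite length, and its limit lies in $\mathbb S$. Markov's inequality gives the last assertion with $M=8^{1/\alpha}L$. ∎

Let $\omega_x$ be the distribution of $X_\infty$ under $\mathbb P_x$.

Let $\xi\in\mathbb S$, $0<r\le1$ and $0<\epsilon\le1/4$. An *$\epsilon$-target at $(\xi,r)$* is a ball $U=B(z,\epsilon r)$ with $z\in\mathbb B$, $|z-\xi|<r$ and $d(z)\ge2\epsilon r$. To such a target we associate the event
$$G=\{\text{the walk visits }U,\text{ and }X_\infty\in\Delta(\xi,r)\}.$$

**Lemma 3.3.** *There are $c,b>0$, depending also on $\epsilon$, such that every $\epsilon$-target satisfies*
$$\mathbb P_y(G)\ge c\,(d(y)/r)^b\qquad\text{for all }y\in\mathbb B\text{ with }|y-\xi|\le10r .$$

*Proof.* Let $\theta=\min(\epsilon,1/20)$. Call $x_0,\dots,x_J$ a *chain* if $|x_{i+1}-x_i|\le d(x_i)/20$ for all $i$, and put $B_i=B(x_i,\theta d(x_i))$.

If $w\in B_i$, then $B_{i+1}\subset B(w,d(w)/4)$, and (b) gives $P_w(B_{i+1})\ge\eta\theta^n$. So the walk from $x_0$ visits $B_1,\dots,B_J$ in consecutive steps with probability at least $(\eta\theta^n)^J$.

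By subdividing a hyperbolic geodesic, any two points $x,x'\in\mathbb B$ can be joined by a chain with
$$J\le C+C\log\Big(1+\frac{|x-x'|}{\min(d(x),d(x'))}\Big).$$
Join $y$ to $z$, and then $z$ to $z'=(1-\frac r{4M})\xi$. This takes at most $C_\epsilon+C\log(10r/d(y))$ links.

A walk following this chain visits $B(z,\theta d(z))\subset U$. It arrives at a point $y'$ with $d(y')\le|y'-\xi|<r/(2M)$. By Lemma 3.2, it then lands in $\Delta(\xi,r)$ with conditional probability at least $1/2$. Multiplying these probabilities proves the lemma. ∎

## 4. The hitting measure and the proof of Theorem A′

The next lemma is the main estimate. Its constant does not depend on the starting point.

**Lemma 4.1.** *For every $\epsilon$-target at $(\xi,r)$ and every $x\in\mathbb B$ with $|x-\xi|\ge10r$,*
$$\omega_x(\Delta(\xi,5r))\le C_\epsilon\,\mathbb P_x(G).$$

*Proof.* For $j\ge1$ put
$$\rho_j=\Big(10-\frac5j\Big)r,\qquad t_j=\frac{\rho_{j+1}-\rho_j}{L^2+M}=\frac{5r}{(L^2+M)\,j(j+1)} .$$
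Let $\tau_j$ be the first time the walk is in $B(\xi,\rho_j)$, and let $a_j=\mathbb P_x(\tau_j<\infty)$. Then $\tau_j\ge\tau_{j+1}\ge1$ and $\omega_x(\Delta(\xi,5r))\le a_1$.

On the event $\{\tau_{j+1}<\infty\}$, let $Y=X_{\tau_{j+1}}$. We distinguish two cases according to the size of $d(Y)$.

First, let $q_j=\mathbb P_x(\tau_{j+1}<\infty,\ d(Y)\ge t_j)$. The strong Markov property and Lemma 3.3 give $\mathbb P_x(G)\ge c(t_j/r)^bq_j$. Hence
$$q_j\le C_\epsilon\, j^{2b}\,\mathbb P_x(G).$$

Second, suppose $d(Y)<t_j$. The position preceding $Y$ lies outside $B(\xi,\rho_{j+1})$, so (3.3) gives
$$|Y-\xi|\ge\rho_{j+1}-L^2t_j=\rho_j+Mt_j .$$
By Lemma 3.2, with conditional probability at least $1/2$ the walk never enters $B(\xi,\rho_j)$.

Together, the two cases give $a_j\le q_j+\frac12a_{j+1}$. Iterating, and using $a_j\le1$, we obtain
$$a_1\le\sum_{j\ge1}2^{1-j}q_j\le C_\epsilon\,\mathbb P_x(G)\sum_{j\ge1}2^{1-j}j^{2b}.$$
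The series converges. ∎

**Corollary 4.2.** *The measure $\mu=\omega_0$ is doubling and gives positive mass to every cap. It satisfies $\mu(\Delta(\xi,r))\le Cr^\delta$ for some $\delta>0$.*

*Proof.* For $r\le1/10$, use the $\frac14$-target centred at $(1-r/2)\xi$. Lemma 4.1 gives
$$\mu(\Delta(\xi,5r))\le C\,\mathbb P_0(G)\le C\mu(\Delta(\xi,r)).$$
For $r\ge1/10$, Lemma 3.3 gives $\mu(\Delta(\xi,r))\ge\mu(\Delta(\xi,1/10))\ge c$. This proves doubling and positivity.

For $r\le1$, choose $\xi'\in\mathbb S$ with $|\xi'-\xi|=3r/4$. Then
$$\Delta(\xi',r/4)\subset\Delta(\xi,r)\setminus\Delta(\xi,r/2),\qquad\Delta(\xi,r)\subset\Delta(\xi',2r).$$
Doubling therefore gives $\mu(\Delta(\xi,r/2))\le(1-c)\mu(\Delta(\xi,r))$. Iteration proves the last assertion. ∎

For an open set $V\subset\mathbb B$, define its *conical limit set* $\operatorname{Con}_\epsilon(V)$ to be the set of $\xi\in\mathbb S$ such that $V$ contains an $\epsilon$-target at $(\xi,r)$ for arbitrarily small $r$. This is a $G_\delta$ set.

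Jones and Ward use the fact that their walk lands in the conical limit set of an orbit if it visits the orbit infinitely often. We need the converse implication for our walk.

**Lemma 4.3.** *For every $x$, $\mathbb P_x$-almost surely on the event $\{X_\infty\in\operatorname{Con}_\epsilon(V)\}$, the walk visits $V$ infinitely often.*

*Proof.* Write $\Gamma=\operatorname{Con}_\epsilon(V)$, and fix $y\in\mathbb B$. For each $\xi\in\Gamma$, choose $r\le d(y)/10$ and an $\epsilon$-target at $(\xi,r)$ contained in $V$. The $5r$-covering lemma selects countably many disjoint caps $\Delta(\xi_i,r_i)$ such that the caps $\Delta(\xi_i,5r_i)$ cover $\Gamma$.

The corresponding events $G_i$ are disjoint, and each implies a visit to $V$. By Lemma 4.1,
$$\omega_y(\Gamma)\le C_\epsilon\sum_i\mathbb P_y(G_i)\le C_\epsilon\,\mathbb P_y(\text{the walk visits }V).\tag{4.1}$$

Let $V_j$ be the event that the walk visits $V$ at some time $\ge j$. For $k\ge j$, the Markov property and (4.1) with $y=X_k$ give
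$$\mathbb P_x(X_\infty\in\Gamma\mid X_0,\dots,X_k)\le C_\epsilon\,\mathbb P_x(V_j\mid X_0,\dots,X_k).$$
Let $k\to\infty$. By Lévy's zero–one law, $\mathbf 1_{\{X_\infty\in\Gamma\}}\le C_\epsilon\mathbf 1_{V_j}$ almost surely. This holds for every $j$, which proves the lemma. ∎

**Proof of Theorem A′.** Start the walk at $0$. By (c), $f(X_k)$ is a bounded martingale. It converges almost surely to a random vector $Z$ with $\mathbb EZ=f(0)$.

Apply Lemma 4.3 to the countably many pairs $(V,\epsilon)$ in which $\epsilon$ is rational and $V=f^{-1}(O)$, where $O\subset\mathbb R^N$ is an open ball with rational centre and radius. Almost every path satisfies all of these conclusions, and along it both $X_k$ and $f(X_k)$ converge. Fix such a path, and put $\xi=X_\infty$.

Let $w$ be any nontangential cluster value of $f$ at $\xi$. Thus, for some $a>1$, there are points $z_i\to\xi$ with
$$|z_i-\xi|<r_i:=a\,d(z_i),\qquad f(z_i)\to w .$$
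Let $O$ be a rational ball containing $w$. By (2.1), if the rational number $\epsilon\le1/(4a)$ is small enough, then $B(z_i,\epsilon r_i)\subset f^{-1}(O)$ for all large $i$. These balls are $\epsilon$-targets at $(\xi,r_i)$, so $\xi\in\operatorname{Con}_\epsilon(f^{-1}(O))$.

It follows that $f(X_k)\in O$ infinitely often, and hence $Z\in\overline O$. Since $O$ can be arbitrarily small, $w=Z$.

So the bounded map $f$ has $Z$ as its only nontangential cluster value at $\xi$. Almost surely, therefore, $X_\infty\in\operatorname{Fat}(f)$ and $f^*(X_\infty)=Z$. This gives $\mu(\operatorname{Fat}(f))=1$ and $\int f^*d\mu=f(0)$.

Finally, $\mu(\operatorname{Fat}(f)\cap\Delta)>0$ for every cap $\Delta$. Corollary 4.2 and the mass distribution principle give $\dim_H(\operatorname{Fat}(f)\cap\Delta)\ge\delta$. ∎

## 5. Proof of Theorem B

This section is independent of Sections 2–4. Put $m=n-1$, $\mathbb H=\mathbb R^m\times(0,\infty)$, and $e=(0,\dots,0,1)$.

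**Proposition 5.1.** *For $0<\varepsilon<1$ there are a set $E_0\subset\mathbb R^m$ with $\dim_HE_0\le m-1+\varepsilon$ and a locally injective quasiregular map $g:\mathbb H\to\mathbb R^n$ such that $g\cdot e>-5$ and*
$$g(y)\cdot e\to+\infty\quad\text{as }y\to(x,0),\qquad\text{for every }x\notin E_0 .$$

Geometrically, we erect pyramids on the boundary of a half-space, then pyramids on their faces, and so on. Different pyramids may overlap in the image. Rotating the grid between generations keeps the distortion bounded.

### Step 1. The grid

Choose orthonormal bases $\mathcal E_0,\dots,\mathcal E_{m-1}$ of $\mathbb R^m$ such that any $m$ vectors, one from each basis, are linearly independent. This can be done inductively, since a generic rotation of a basis avoids finitely many given proper subspaces. Extend the sequence by $\mathcal E_{k+m}=\mathcal E_k$. There are only finitely many selections, so for some $c_0>0$,
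$$\max_{k\le j<k+m}|\zeta_j\cdot v|\ge c_0|v|\qquad\text{whenever }\zeta_j\in\pm\mathcal E_j,\ v\in\mathbb R^m .\tag{5.1}$$

We define families $\mathcal Q_k$ of disjoint open cubes with axes $\mathcal E_k$. Let $\mathcal Q_0$ consist of the cubes of a unit lattice.

Up to a null set, a cube $Q\in\mathcal Q_k$ is the union of $2m$ open pyramids $P$, each with apex at the centre of $Q$ and a facet of $Q$ as base. On each $P$, the function $\operatorname{dist}(\cdot,\partial Q)$ is affine, with gradient in $\pm\mathcal E_k$.

Take the standard Whitney decomposition of each $P$, with axes $\mathcal E_{k+1}$, and divide each Whitney cube into $200^m$ equal cubes. The resulting open cubes $Q'$ are the *children* of $Q$. They cover $Q$ up to a null set, and
$$200\operatorname{diam}Q'\le\operatorname{dist}(x,\partial P)\le1000\operatorname{diam}Q'\qquad(x\in Q'\subset P).\tag{5.2}$$
Let $\mathcal Q_{k+1}$ be the family of all children of cubes in $\mathcal Q_k$.

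Put $h_k(x)=\operatorname{dist}(x,\mathbb R^m\setminus\bigcup\mathcal Q_k)$. This function is 1-Lipschitz and equals $\operatorname{dist}(x,\partial Q)$ on $Q\in\mathcal Q_k$. We have $h_0\le1/2$, and by (5.2),
$$h_{k+1}\le h_k/200.\tag{5.3}$$

### Step 2. The exceptional set

Let $\gamma=1-\varepsilon/2$. Since $\gamma<1$, the function $\operatorname{dist}(\cdot,\partial P)^{-\gamma}$ is integrable on any bounded convex polytope $P$. For $Q\in\mathcal Q_k$, scaling and (5.2) give
$$\int_Qh_{k+1}^{-\gamma}=C\sum_{Q'}|Q'|(\operatorname{diam}Q')^{-\gamma}\le C'\sum_P\int_P\operatorname{dist}(x,\partial P)^{-\gamma}dx=C_1\int_Qh_k^{-\gamma},$$
where $C_1=C_1(m,\gamma)$. Hence $\int_{B(0,R)}h_k^{-\gamma}\le C_RC_1^k$ for every $R$.

Fix $\rho\in(0,1)$ with $C_1\rho^{\varepsilon/2}<1$, and define
$$E_0=\{x:\ h_k(x)\le\rho^k\text{ for infinitely many }k\}.$$

Take a maximal $\rho^k$-separated subset of $\{h_k\le\rho^k\}\cap B(0,R)$, and let $N_k$ be its cardinality. The balls of radius $\rho^k/2$ about its points are disjoint and lie in $\{h_k\le2\rho^k\}\cap B(0,R+1)$. Chebyshev's inequality gives $N_k\le C'_RC_1^k\rho^{(\gamma-m)k}$. Therefore
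$$\sum_kN_k\,\rho^{(m-1+\varepsilon)k}\le C'_R\sum_k(C_1\rho^{\varepsilon/2})^k<\infty .$$
The balls of radius $\rho^k$ about the same points cover $\{h_k\le\rho^k\}\cap B(0,R)$. It follows that $\dim_HE_0\le m-1+\varepsilon$.

Now choose the gain $\Lambda\ge10$ so that $\Lambda\rho^2>1$. Set $M_0=1$ and
$$M_{k+1}=\Lambda M_k\quad(k\text{ even}),\qquad M_{k+1}=10M_k\quad(k\text{ odd}).$$
Then $M_k\ge\Lambda^{k/2}$. Together with (5.3), this shows that for $x\notin E_0$,
$$h_k(x)>0\ \text{ for all }k,\qquad M_kh_k(x)\to\infty .\tag{5.4}$$

### Step 3. The faces

We construct maps $F_k:\mathbb R^m\to\mathbb R^n$ that are affine on each $Q\in\mathcal Q_k$, with injective linear part $A_Q$ satisfying $\|A_Q\|\le M_k$. Start with $F_0(x)=(x,0)$.

Given $F_k$ and $Q\in\mathcal Q_k$, let $\nu_Q$ be the unit normal to the range of $A_Q$ for which $\det(A_Q,-\nu_Q)>0$. Here $(A,w)$ denotes the matrix $A$ with the column $w$ appended. Define
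$$w_Q=\begin{cases}\nu_Q+8e,&k\text{ even and }\nu_Q\cdot e\ge0,\\ \nu_Q-8e,&k\text{ even and }\nu_Q\cdot e<0,\\ \nu_Q+2e,&k\text{ odd}.\end{cases}$$
Let $w_k=w_Q$ on each $Q\in\mathcal Q_k$, and $w_k=0$ elsewhere. Put
$$F_{k+1}=F_k+M_kh_kw_k .$$
The even steps turn the faces nearly vertical, which lets the odd steps push upwards.

Clearly $|w_Q|\le9$, and $w_Q\cdot e\ge1$ when $k$ is odd. We verify inductively that the construction can continue, and that
$$w_Q\cdot\nu_Q\ge\tfrac12.\tag{5.5}$$

For even $k$, (5.5) is immediate. Suppose it holds for some $Q\in\mathcal Q_k$, with $k$ of either parity. Let $Q'$ be a child of $Q$, and let $\zeta\in\pm\mathcal E_k$ be the value of $\nabla h_k$ on $Q'$. Then $F_{k+1}$ is affine on $Q'$, with
$$A_{Q'}v=A_Qv+M_k(\zeta\cdot v)\,w_Q .\tag{5.6}$$
Thus $\|A_{Q'}\|\le10M_k\le M_{k+1}$. Column operations give
$$\det(A_{Q'},-w_Q)=\det(A_Q,-w_Q)=(w_Q\cdot\nu_Q)\det(A_Q,-\nu_Q)>0 .$$
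Hence $A_{Q'}$ is injective, and
$$w_Q\cdot\nu_{Q'}>0.\tag{5.7}$$

It remains to check (5.5) for $Q'$ when $k$ is even. Take $v=\zeta$ in (5.6), and take the inner product with $\nu_{Q'}$. This gives $|w_Q\cdot\nu_{Q'}|\le\|A_Q\|/M_k\le1$. Since $w_Q=\nu_Q\pm8e$, we get $|e\cdot\nu_{Q'}|\le1/4$. So
$$w_{Q'}\cdot\nu_{Q'}=1+2e\cdot\nu_{Q'}\ge\tfrac12,$$
which completes the induction.

Next we bound $A_Q$ from below. Taking the inner product of (5.6) with $\nu_Q$ gives the first inequality below, and the second then follows from (5.6):
$$|A_{Q'}v|\ge\tfrac12M_k|\zeta\cdot v|,\qquad |A_Qv|\le19\,|A_{Q'}v| .$$
Let $Q\in\mathcal Q_k$ with $k\ge m$, and let $\zeta_j$ be the value of $\nabla h_j$ on $Q$, for $j<k$. Applying these inequalities to the ancestors of $Q$ and using (5.1), we find
$$|A_Qv|\ge\tfrac12\,19^{-m}M_{k-m}\max_{k-m\le j<k}|\zeta_j\cdot v|\ge\tfrac12c_0(19\Lambda)^{-m}M_k|v| .$$
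For $k<m$, we have instead $|A_Qv|\ge19^{-m}|v|\ge(19\Lambda)^{-m}M_k|v|$.

Now $\det(A_Q,-\nu_Q)$ is the product of the singular values of $A_Q$. By (5.5), the square matrices $T_Q=(A_Q,-M_kw_Q)$ therefore satisfy
$$\|T_Q\|\le10M_k,\qquad\det T_Q\ge cM_k^n,\tag{5.8}$$
with $c>0$ independent of $k$ and $Q$.

### Step 4. The quasiregular map

For $(x,t)\in\mathbb H$, put $s_k(x,t)=0$ if $h_k(x)=0$. Otherwise put
$$s_k(x,t)=h_k(x)\,\min\Big\{1,\ \frac{(h_k(x)-t)_+}{h_k(x)-h_{k+1}(x)}\Big\}.$$
Thus $s_k=0$ for $t\ge h_k(x)$, and $s_k=h_k$ for $t\le h_{k+1}(x)$. Define
$$g(x,t)=\big(x,(t-h_0(x))_+\big)+\sum_{k\ge0}M_k\,s_k(x,t)\,w_k(x).\tag{5.9}$$
By (5.3), the sum is locally finite in $\mathbb H$.

*Regularity.* For $Q\in\mathcal Q_k$, consider the layer
$$\Omega_Q=\{(x,t):x\in Q,\ h_{k+1}(x)<t<h_k(x)\}.$$
On it, $s_k=q\,(h_k-t)$, where $q=h_k/(h_k-h_{k+1})$. By (5.3), we have $1\le q\le2$ and, almost everywhere, $|\nabla q|\le2/(h_k-h_{k+1})$. Hence
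$$1\le-\partial_ts_k\le2,\qquad|\nabla_xs_k|\le4\qquad\text{a.e. on }\Omega_Q.\tag{5.10}$$
So $s_k$ is Lipschitz on $Q\times(0,\infty)$, with an absolute constant. Since $0\le s_k\le h_k$, the product $s_kw_k$ is Lipschitz on all of $\mathbb H$. Thus $g$ is locally Lipschitz.

*Distortion.* On $\Omega_Q$ we have $g=F_k(x)+M_ks_kw_Q$, and so
$$Dg=T_Q\begin{pmatrix}I&0\\-\nabla_xs_k&-\partial_ts_k\end{pmatrix}.$$
By (5.8) and (5.10), $\|Dg\|^n\le K\det Dg$ almost everywhere on $\Omega_Q$, with $K$ independent of $Q$ and $k$.

On $\{t>h_0(x)\}$, the map $g$ is the shear $(x,t-h_0(x))$, which has Jacobian $1$ and derivative of norm at most $2$. This region and the layers cover $\mathbb H$ apart from the graphs of the $h_k$, which are null sets. Therefore $g$ is quasiregular.

*Local injectivity.* The formulas above show that $g$ is injective on $\{t\ge h_0\}$. They also show that it is injective on each layer together with its bounding graphs in $\mathbb H$. So we need only consider a point with $t=h_k(x)>0$, where $x\in Q\in\mathcal Q_k$.

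Nearby points $(x',t')$ on or below this graph are mapped to $F_k(x')+\tau w_Q$ with $\tau\ge0$. Nearby points above it are mapped to $F_k(x')-\tau w_{Q^*}$ with $\tau>0$, where $Q^*$ is the parent of $Q$. (For $k=0$, read $w_{Q^*}=-e=\nu_Q$.) By (5.5) and (5.7), these two sets of images lie on opposite sides of the hyperplane containing $F_k(Q)$. Hence $g$ is locally injective.

### Step 5. Boundary behaviour

If $s_{k+1}>0$, then $s_k=h_k$. So (5.3) gives $s_{k+1}\le s_k/200$ everywhere. For odd $k$, it follows that
$$\big(M_ks_kw_k+M_{k+1}s_{k+1}w_{k+1}\big)\cdot e\ge M_ks_k-90M_ks_{k+1}\ge\tfrac12M_ks_k .$$
The term $k=0$ in (5.9) contributes at least $-9/2$ to $g\cdot e$. Consequently
$$g\cdot e\ge-\frac92+\frac12\sum_{k\text{ odd}}M_ks_k>-5.$$

Let $x\notin E_0$, and let $k$ be odd. Since $h_{k+1}(x)>0$, we have $s_k(x',t)=h_k(x')$ for all $(x',t)$ sufficiently close to $(x,0)$. Thus
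$$\liminf_{y\to(x,0)}g(y)\cdot e\ge-\tfrac92+\tfrac12M_kh_k(x).$$
By (5.4), the right side tends to infinity with $k$. This proves Proposition 5.1. ∎

### Step 6. Passing to bounded maps

Let $T:\mathbb B\to\mathbb H$ be a sense-preserving Möbius transformation. Put
$$\tilde g=g\circ T+6e,\qquad E=T^{-1}\big((E_0\times\{0\})\cup\{\infty\}\big).$$
Then $\dim_HE\le n-2+\varepsilon$. The map $\tilde g:\mathbb B\to\mathbb H$ is quasiregular and locally injective, and it tends to $\infty$ at every point of $\mathbb S\setminus E$. Hence
$$f_2=T^{-1}\circ\tilde g-T^{-1}(\infty)$$
has the required properties.

To obtain $f_1$, we wrap $\mathbb H$ around a solid torus. For $y\in\overline{\mathbb H}\setminus\{0\}$, put
$$u=\log|y|,\qquad\chi=\frac{(y_1,\dots,y_m)}{|y|+y_n}.$$
These are smooth coordinates, and $|\chi|\le1$. Define
$$\Phi(y)=\big(\chi_1,\dots,\chi_{m-1},\ (2+\chi_m)\cos u,\ (2+\chi_m)\sin u\big).$$

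The map $\Phi$ is bounded, and its derivative is invertible on $\overline{\mathbb H}\setminus\{0\}$. After changing the sign of its last coordinate if necessary, it is sense-preserving. It is invariant under dilation by $\exp(2\pi)$, so its distortion is bounded by compactness. Therefore $f_1=\Phi\circ\tilde g$ is bounded, locally injective and quasiregular.

Along any curve ending at a point of $\mathbb S\setminus E$, the continuous function $\log|\tilde g|$ tends to $+\infty$. The $m$-th coordinate of $f_1$ therefore takes values $\ge1$ and values $\le-1$ arbitrarily far along the curve. So $f_1$ has no limit along it. This proves Theorem B. ∎

**Remark.** Theorems A and B answer both questions of Section 1, but they do not determine the smallest possible dimension of $\operatorname{Fat}(f)$. In particular, for $n\ge3$ I do not know whether it can be less than $n-2$.
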